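\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\I}{\mathbb I}
\newcommand{\XX}{\mathcal X}
\newcommand{\WW}{\mathcal W}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\LL}{\mathcal L}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\DD}{\mathcal D}
\newcommand{\fb}{\mathfrak b}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\lip}{Lip}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Mixing at the optimal rate for the undamped white-forced critical SQG equation in the whole space}
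\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the critical surface quasi-geostrophic equation on $\R^2$, without damping, driven by a non-degenerate white-in-time flux of arbitrary size. We prove that it has a unique stationary measure. For initial data in $\dot H^{-s}$, $\frac12<s<1$, the law of the solution converges to this measure in the dual-Lipschitz metric over $\dot H^{-1/2}$ at the rate $t^{-q}$ for every $q<s-\frac12$. The exponent $s-\frac12$ cannot be improved.

The linear part of the equation has neither a compact resolvent nor a spectral gap. We recover compactness with the space-time Muckenhoupt weight of Nersesyan and Zhao. The gap is replaced by a Foia\c s--Prodi type estimate in which the controlled region of space and frequency expands slowly with time.

\medskip\noindent
{\bf AMS subject classifications:} 35Q86, 35R60, 37A25, 37L40, 60H15

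\medskip\noindent
{\bf Keywords:} Stochastic SQG equation, critical dissipation, polynomial mixing, Foia\c s--Prodi estimate, weighted growth estimates
\end{abstract}

\tableofcontents

\section{Introduction}

The ergodic theory of white-forced dissipative PDEs was developed on bounded domains; see \cite{KS12}. It relies on two properties of the linear part of the equation: the resolvent is compact, and the spectrum is separated from zero. In the whole space both properties fail. Nersesyan and Zhao \cite{NZ24a,NZ24b} showed how to do without the first one. They measure the spatial tails of solutions with a weight that vanishes at the initial time and becomes unbounded as $t\to\infty$. The second property is kept in their work by means of a damping term.

This leaves the question of whether an incompressible fluid model in the whole space is mixing when no damping is added. Perturbations of large scale then decay arbitrarily slowly, while the nonlinearity may amplify those of moderate scale at a fixed exponential rate. We answer this question for the surface quasi-geostrophic (SQG) equation with critical dissipation. It is a natural model for the purpose, since Ekman friction enters it as the operator $(-\Delta)^{1/2}$ rather than as a term of order zero.

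\subsection{The main result}

Let $\Lambda:=(-\Delta)^{1/2}$ and $\RR:=\nabla\Lambda^{-1}$. We study the problem
\begin{equation}\label{SQG}
\begin{cases}
\partial_t\theta+u\cdot\nabla\theta+\kappa\Lambda\theta=\diver(h+\eta),\qquad x\in\R^2,\\
u=\RR^\perp\theta,\\
\theta|_{t=0}=\theta_0,
\end{cases}
\end{equation}
where $\kappa>0$, $h$ is a deterministic vector field, and
\[
\eta(t):=\partial_t\sum_{j=1}^\infty b_j\beta_j(t)e_j .
\]
Here $\{e_j\}$ is an orthonormal basis in $L^2(\R^2;\R^2)$, $b_j\ne0$ are real numbers, and $\{\beta_j\}$ are independent standard Brownian motions on a filtered probability space $(\Omega,\mathscr F,\mathscr F_t,\PP)$ satisfying the usual conditions.

We write $\|\cdot\|$ for the $L^2$-norm and $\|\theta\|_s:=\|\Lambda^s\theta\|$ for the norm of $\dot H^s$. The phase space is
\[
\XX:=\{\theta\in H\cap L^2:\ \theta\in C^\alpha\text{ for some }\alpha\in(0,1)\},\qquad H:=\dot H^{-1/2}.
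\]
It is a countable union of closed subsets of $H$, and we give it the metric of $H$. Let $\WW^m$ be the weighted Sobolev space with the norm
\[
\|g\|_{\WW^m}^2:=\sum_{|\beta|\le m}\|(1+|x|^2)^{m/2}\partial^\beta g\|^2 .
\]
We assume that the force is regular and localized,
\begin{equation}\label{reg}
h\in\WW^5,\qquad \sum_{j=1}^\infty b_j^2\|e_j\|_{\WW^5}^2<\infty,
\end{equation}
and that the noise is non-degenerate: for some integer $m\ge5$ and some $C>0$,
\begin{equation}\label{nondeg}
\sum_{j=1}^\infty b_j^{-2}\langle g,e_j\rangle^2\le C\|g\|_{\WW^m}^2\qquad\text{for all }g\in\WW^m .
\end{equation}
For example, let $e_j$ be the Hermite functions times the coordinate vectors, ordered by degree. Then both conditions on the noise hold if $cj^{-k}\le|b_j|\le Cj^{-4}$ for some $k\ge4$ and $c,C>0$.

\begin{maintheorem}
Under the conditions \eqref{reg} and \eqref{nondeg}, for any $\kappa>0$, the problem \eqref{SQG} is globally well-posed in $\XX$ and has a unique stationary measure $\mu$ on $\XX$. Moreover, the following holds for any $s\in(\frac12,1)$.
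\begin{itemize}
\item[\bf(i)] For any $q\in(0,s-\frac12)$, there are $C,k>0$ such that
\begin{equation}\label{rate}
\Big|\E f(\theta(t))-\int_\XX f\dd\mu\Big|\le C\|f\|_{\lip}(1+t)^{-q}\big(1+\|\theta_0\|+\|\theta_0\|_{-s}\big)^k
\end{equation}
for all $t\ge0$, $\theta_0\in\XX\cap\dot H^{-s}$, and bounded Lipschitz functions $f:H\to\R$.
\item[\bf(ii)] For any $q>s-\frac12$, there is $\theta_0\in\XX\cap\dot H^{-s}$ for which \eqref{rate} fails, whatever the constants $C$ and $k$.
\end{itemize}
\end{maintheorem}

There is no smallness assumption on the force or on the initial condition, and no weighted norm of $\theta_0$ is required to be finite. Part (ii) shows that the slow rate is a property of the equation. In particular, mixing is not exponential.

The divergence form of the force is the analogue of the usual zero-mean condition on the torus. For a noise with non-zero mean, even the solution of the linear equation leaves $H$ or grows in it without bound.

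The condition \eqref{nondeg} requires all modes to be excited, and our proof uses this. We do not know whether finitely many modes suffice in the absence of damping. The endpoint $q=s-\frac12$ is also left open.

\subsection{Literature review and the scheme of the proof}

The space-time weight was introduced for the Ginzburg--Landau equation in \cite{NZ24a}. In \cite{NZ24b}, a uniform Muckenhoupt bound made it compatible with the Leray projector, which led to mixing for the damped Navier--Stokes system on $\R^2$. Mixing has since been proved for wave equations \cite{G24}, viscous conservation laws \cite{GL26}, and the Schr\"odinger equation \cite{NP26} on the line, and for the Navier--Stokes system in a pipe \cite{Z26}. All of these works have a spectral gap, which comes either from damping or from the Poincar\'e inequality. Uniqueness results without a gap are known for the Burgers equation \cite{BL19,DGR21}, but they use comparison and contraction principles that the SQG equation does not have.

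For the stochastic SQG equation, R\"ockner, Zhu and Zhu \cite{RZZ15} proved uniqueness and mixing on the torus with subcritical dissipation, using a coupling in $H^{-1/2}$. The related paper \cite{CGV14} treats the fractionally dissipated Euler equations, also on the torus. On $\R^2$, convergence to a steady state at a sharp polynomial rate was obtained in \cite{HS21} for small deterministic forces. To our knowledge, the Main Theorem is the first mixing result for a white-forced incompressible fluid model in the whole space without damping.

The proof starts from a classical cancellation \cite{Res95,Mar08}. The $H$-norm of the difference of two solutions cannot grow as long as one of the two velocities is small in $L^\infty$. Our main task is to show that, for any $\delta>0$ and all large $t$, the velocity is small in $L^\infty$ apart from a piece located at $|x|\lesssim t^\delta$ and at frequencies of order at most $t^\delta$. Localization in space comes from the weight of \cite{NZ24b}. Localization in frequency comes from a H\"older estimate with exponent of order $1/\|\theta\|_{L^\infty}$. For this estimate to be useful, $\|\theta(t)\|_{L^\infty}$ must grow more slowly than $\log t$, and we prove the bound $(\log t)^{7/8}$.

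We then cancel the harmful effect of the localized piece by a feedback of size $t^{C\delta}$ times the difference. The $H$-norm of the difference becomes non-increasing, so there are no periods of growth for a damping term to compensate. The Fourier splitting method of Schonbek \cite{Sch85} gives polynomial decay, which is fast enough for the feedback to have a finite cost in the Girsanov theorem.

The use of the Girsanov theorem follows the generalized coupling method; see \cite{KS12,HMS11,BKS20}. The H\"older estimate adapts the arguments of \cite{KNV07,Kis11,CV12,CTV15,CCV16} to a force that is white in time.

\smallskip
Section~\ref{S2} states the recurrence and squeezing properties on which the proof rests. Section~\ref{S3} contains the growth estimates, and Section~\ref{S4} the Foia\c s--Prodi type estimate. The two properties are verified in Section~\ref{S5}, and the Main Theorem is derived in Section~\ref{S6}. Well-posedness, smoothing, and the weighted bound for $\RR$ are treated in the Appendix.

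\subsubsection*{Notation}

The norm of $C^\alpha$ is $\|\cdot\|_{L^\infty}+[\,\cdot\,]_\alpha$. For $s\in(\frac12,1)$, we set
\[
\NN_s(\theta):=\|\theta\|+\|\theta\|_{-s},\qquad\text{so that}\quad \|\theta\|_{-1/2}\le\NN_s(\theta).
\]
For $f:H\to\R$, $\|f\|_{\lip}$ is the sum of the supremum of $|f|$ and the Lipschitz constant of $f$. For finite measures, $(f,\lambda):=\int f\dd\lambda$ and
\[
\|\lambda-\lambda'\|_\LL^*:=\sup_{\|f\|_{\lip}\le1}|(f,\lambda)-(f,\lambda')| .
\]
We fix a smooth radial function $\chi:\R^2\to[0,1]$ equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$, and use three operators:
\begin{itemize}
\item $S_K$ is the Fourier multiplier with symbol $\chi(\xi/K)$;
\item $\Pi_\ell$ is the Fourier projection onto $\{|\xi|\le1/\ell\}$;
\item $J_N$ is the convolution with $N^2j(Nx)$, where $j\ge0$ is smooth, is supported in the unit ball, and has integral $1$.
\end{itemize}
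The operator $\RR$ is an isometry from $L^2$ into $L^2(\R^2;\R^2)$, and $\Lambda=-\diver\RR$. We use the classical bounds
\begin{equation}\label{Riesz}
[\RR f]_\alpha\lesssim\alpha^{-1}[f]_\alpha,\qquad \|\RR f\|_{L^\infty}\lesssim\alpha^{-1}[f]_\alpha+\|f\|,\qquad 0<\alpha\le\tfrac12 .
\end{equation}
Constants denoted by $C$, $c$ or hidden in $\lesssim$ are deterministic. They may depend on $h$, on the noise, and on $s$.

\section{Recurrence and squeezing properties}\label{S2}

The substitution $\theta(t)=\kappa\theta_1(\kappa t)$ only multiplies $h$ and $b_j$ by constants, so we assume that $\kappa=1$. Setting $G(t):=th+\sum_jb_j\beta_j(t)e_j$, we write \eqref{SQG} as
\begin{equation}\label{int}
\theta(t)+\int_0^t\big(\diver(u\theta)+\Lambda\theta\big)\dd t'=\theta_0+\diver G(t).
\end{equation}
This equation can be solved path by path. The following result is proved in Appendix~\ref{SA}.

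\begin{proposition}\label{WP}
Let $\theta_0\in\XX$ and $G\in C([0,T];\WW^5)$ with $G(0)=0$. Then \eqref{int} has a unique solution $\theta=S(\theta_0,G)$ such that, for some $\alpha>0$,
\[
\theta\in C([0,T];H\cap L^2)\cap L^2(0,T;H^{1/2})\cap L^\infty(0,T;C^\alpha).
\]
For fixed $\theta_0$, the exponent $\alpha$ and the norm in $L^\infty(0,T;L^2\cap C^\alpha)$ are uniform over bounded sets of paths $G$. The value $\theta(t)$ is a Borel function of $\theta_0$ and $G|_{[0,t]}$. If $\tilde\theta=S(\tilde\theta_0,G+\int_0^\cdot g\dd t')$ with $g\in L^2(0,T;\WW^5)$, then
\begin{equation}\label{stab}
\|\theta(t)-\tilde\theta(t)\|_{-1/2}^2\le C\Big(\|\theta_0-\tilde\theta_0\|_{-1/2}^2+\int_0^t\|g\|^2\dd t'\Big),
\end{equation}
where $C$ depends only on $T$, $\alpha$, and the norm of $\theta$ in $L^\infty(0,T;L^2\cap C^\alpha)$.
\end{proposition}

Thus \eqref{SQG} defines a Markov family in $\XX$. We denote by $P_t(\theta_0,\cdot)$ its transition function, and by $P_t$ and $P_t^*$ the associated operators on functions and on finite measures. By \eqref{stab}, $P_t$ maps $C_b(\XX)$ into itself. The Main Theorem will be deduced from the next statement.

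\begin{theorem}\label{T2}
For any $s\in(\frac12,1)$, there is $A>0$ such that the set $B:=\{\theta\in\XX:\NN_s(\theta)\le A\}$ has the following properties.
\begin{enumerate}
\item {\bf(Recurrence)} Let $s_1\in(s,1)$ and $\tau\ge1$, and let $\lambda,\lambda'$ be probability measures on $\XX$ concentrated on $\{\NN_{s_1}\le\tau^{s_1-s}\}$. Then there is $t\in[0,\tau]$ such that $P_t^*\lambda(B)\ge\frac12$ and $P_t^*\lambda'(B)\ge\frac12$.
\item {\bf(Polynomial squeezing)} For any $q\in(0,s-\frac12)$, there are $\delta_1,T_0,C>0$ with the following property. If $\lambda,\lambda'$ are probability measures on $B$ and $\tau\ge T_0$, then there are non-negative measures $\nu\le P_\tau^*\lambda$ and $\nu'\le P_\tau^*\lambda'$ such that
\begin{equation}\label{squeeze}
\nu(\XX)=\nu'(\XX)\ge\delta_1,\qquad \sup_{t\ge0}\|P_t^*\nu-P_t^*\nu'\|_\LL^*\le C\tau^{-q}.
\end{equation}
\end{enumerate}
\end{theorem}

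\section{Growth estimates for solutions}\label{S3}

In this section, $\theta$ is the solution issued from $\theta_0\in\XX$, and
\[
\EE_0(t):=\|\theta(t)\|_{-1/2}^2,\qquad \EE_1(t):=\|\theta(t)\|^2,\qquad \EE_2(t):=\|\theta(t)\|_{1/2}^2 .
\]

\subsection{Energy balances and low frequencies}

The nonlinear term is orthogonal to $\theta$ and to $\Lambda^{-1}\theta$. Hence the It\^o formula gives, for $i=0,1$,
\[
\mathrm d\EE_i+2\EE_{i+1}\dd t=\Big(2\langle\Lambda^{i-1}\theta,\diver h\rangle+\sum_jb_j^2\|\diver e_j\|_{(i-1)/2}^2\Big)\dd t+\mathrm dM_i,
\]
where $M_i:=2\sum_jb_j\int_0^\cdot\langle\Lambda^{i-1}\theta,\diver e_j\rangle\dd\beta_j$. Since
\[
|\langle\Lambda^{i-1}\theta,\diver e\rangle|\le\EE_{i+1}^{1/2}\|e\|_{H^1},
\]
we have $\mathrm d\langle M_i\rangle\le C\EE_{i+1}\dd t$. Fix a small $\gamma>0$ and set $\tilde M_i:=\gamma M_i-\frac{\gamma^2}2\langle M_i\rangle$. The Young inequality yields, for all $0\le t'\le t$,
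\begin{equation}\label{bal}
\EE_i(t)+\int_{t'}^t\EE_{i+1}\le\EE_i(t')+C(t-t')+\gamma^{-1}\big(\tilde M_i(t)-\tilde M_i(t')\big).
\end{equation}
After localization, it follows that
\begin{equation}\label{mean}
\E\int_0^t\EE_{i+1}\le\EE_i(0)+Ct .
\end{equation}

We introduce the processes
\[
\zeta(t):=\int_0^te^{-(t-t')}\dd G(t'),\qquad z:=\diver\zeta,\qquad v:=\theta-z .
\]
Then $\sup_t\E\|\zeta(t)\|_{\WW^5}<\infty$, and
\begin{equation}\label{veq}
\partial_tv+\Lambda v=-\diver(u\theta)+z-\Lambda z,\qquad v(0)=\theta_0 .
\end{equation}

\begin{lemma}\label{low}
Let $Q:=\EE_1+\|\zeta\|_{\WW^5}$. For any $s\in[\frac12,1)$ and $\ell\ge1$,
\[
\|\Pi_\ell(\theta(t)-e^{-t\Lambda}\theta_0)\|_{-s}\lesssim\ell^{s-2}\|\zeta(t)\|_{\WW^5}+\int_0^t(\ell+t-t')^{s-2}Q(t')\dd t'.
\]
\end{lemma}

\begin{proof}
We have $\|u\theta\|_{L^1}\le\EE_1$ and $\|\zeta\|_{L^1}\lesssim\|\zeta\|_{\WW^5}$. Thus, for $|\xi|\le1$, the Fourier transform of the right-hand side of \eqref{veq} is bounded by $C|\xi|Q$, and that of $z$ by $C|\xi|\|\zeta\|_{\WW^5}$. It remains to use the Duhamel formula and the inequality
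\begin{equation}\label{kernel}
\Big(\int_{|\xi|\le1/\ell}|\xi|^{2-2s}e^{-2t|\xi|}\dd\xi\Big)^{1/2}\lesssim(\ell+t)^{s-2},\qquad t\ge0.\qedhere
\end{equation}
\end{proof}

From now on, $s\in(\frac12,1)$ is fixed.

\begin{corollary}\label{cesaro}
For any $\theta_0\in\XX$ and $\tau>0$,
\[
\frac1\tau\int_0^\tau\E\,\NN_s\big(\theta(t)-e^{-t\Lambda}\theta_0\big)\dd t\lesssim1+\tau^{-1}\|\theta_0\|_{-1/2}^2 .
\]
\end{corollary}

\begin{proof}
Note that $\NN_s(f)\le\|\Pi_1f\|_{-s}+2\|f\|$. For the first term, apply Lemma~\ref{low} with $\ell=1$, the integrability of $(1+t)^{s-2}$, and \eqref{mean} with $i=0$. For the second, use \eqref{mean} and the bound $\|e^{-t\Lambda}\theta_0\|\le t^{-1/2}\|\theta_0\|_{-1/2}$.
\end{proof}

\subsection{Logarithmic growth of the energy}

In the rest of this section, we assume that
\begin{equation}\label{Rdef}
\NN_s(\theta_0)^2\le R,\qquad R\ge2,
\end{equation}
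and set $r(t):=R+2\log(1+t)$. Unless stated otherwise, constants do not depend on $R$. The fluctuations of the noise are measured by
\begin{gather*}
U_i(t):=\tilde M_i(t)-\min_{t'\le t}\tilde M_i(t'),\qquad i=0,1,\\
U_2(t):=\gamma\sup_{(t-1)\vee0\le t_1<t_2\le t}\frac{\|G(t_2)-G(t_1)\|_{\WW^5}^2}{(t_2-t_1)^{2/3}} .
\end{gather*}
We define the stopping time
\begin{equation}\label{sigma}
\sigma:=\inf\Big\{t\ge0:\max_{0\le i\le2}U_i(t)\ge r(t)\Big\}.
\end{equation}

\begin{lemma}\label{tail}
If $\gamma$ is small enough, then for any $\tau\ge0$,
\[
\PP\{\tau\le\sigma<\infty\}\lesssim Re^{-R}(1+\tau)^{-1}.
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{Utail}
\PP\Big\{\sup_{t\le T}U_i(t)\ge x\Big\}\lesssim(R+T)e^{-x},\qquad i=0,1,2 .
\end{equation}
For $i=2$, this follows from the Fernique theorem in $C^{1/3}([n,n+2];\WW^5)$ and a union bound over the integers $n\le T$.

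Let $i\in\{0,1\}$. The process $e^{\tilde M_i}$ is a local martingale, and the running minimum of $\tilde M_i$ moves only when $U_i=0$. By the product rule, $e^{U_i(t)}+\min_{t'\le t}\tilde M_i(t')$ is therefore a local martingale starting from $1$. We stop it when $U_i$ reaches $x$ and use the Doob inequality and \eqref{mean}:
\[
e^x\,\PP\Big\{\sup_{t\le T}U_i\ge x\Big\}\le1+\E\sup_{t\le T}(-\tilde M_i)\lesssim1+\E\langle M_i\rangle(T)\lesssim R+T .
\]
This proves \eqref{Utail}.

On the event $\{\tau\le\sigma<\infty\}$, we have $U_i(t)\ge r(t)$ for some $i$ and some $t\ge\tau$. Apply \eqref{Utail} on each interval $2^n(1+\tau)\le1+t\le2^{n+1}(1+\tau)$, with $x=R+2\log(2^n(1+\tau))$, and sum over $n\ge0$.
\end{proof}

Integration by parts gives
\[
\zeta(t)=e^{-t}G(t)+\int_0^te^{-(t-t')}(G(t)-G(t'))\dd t'.
\]
For $t'\le t<\sigma$, we have $\|G(t)-G(t')\|_{\WW^5}\lesssim(1+t-t')r(t)^{1/2}$. Hence
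\begin{equation}\label{zeta}
\|\zeta(t)\|_{\WW^5}\lesssim r(t)^{1/2},\qquad t<\sigma .
\end{equation}

In the balances \eqref{bal}, the dissipation does not control the quantity being dissipated. The next proof closes them with the help of Lemma~\ref{low}.

\begin{proposition}\label{growth}
For $t<\sigma$, we have $\|\theta(t)\|^2\lesssim r(t)$ and $\NN_s(\theta(t))\lesssim r(t)$.
\end{proposition}

\begin{proof}
Fix $T<\sigma$, and let $r:=r(T)$ and $Y:=r+\sup_{t\le T}\EE_0(t)$. By \eqref{bal}, for $0\le t'\le t\le T$,
\begin{equation}\label{two}
\int_{t'}^t\EE_1\lesssim Y+(t-t'),\qquad \EE_1(t)\le\EE_1(t')+C(t-t')+Cr .
\end{equation}

{\it Step 1.} If $t\ge Y^{1/2}$, we average the second inequality over $t'\in[t-Y^{1/2},t]$ and use the first one. If $t<Y^{1/2}$, we take $t'=0$. In both cases,
\begin{equation}\label{E1}
\EE_1(t)\lesssim Y^{1/2}+r .
\end{equation}

{\it Step 2.} By \eqref{zeta} and \eqref{two}, $\int_{t'}^tQ\lesssim Y+r^{1/2}(t-t')$. An integration by parts then shows that
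\[
\int_0^t(\ell+t-t')^{-3/2}Q(t')\dd t'\lesssim\ell^{-3/2}Y+\ell^{-1/2}r^{1/2},\qquad\ell\ge1 .
\]
We combine this with Lemma~\ref{low} for the exponent $\frac12$, the inequality $\EE_0\le\|\Pi_\ell\theta\|_{-1/2}^2+\ell\EE_1$, and \eqref{E1}. The result is
\[
Y\le C_1\big(\ell^{-3}Y^2+\ell(Y^{1/2}+r)\big)
\]
for some $C_1\ge1$ and all $\ell\ge1$. The choice $\ell=(2C_1Y)^{1/3}$ gives $Y^{2/3}\lesssim Y^{1/2}+r$, so that $Y\lesssim r^{3/2}$.

Now \eqref{E1} implies that $\EE_1\lesssim r$, and hence $Q\lesssim r$, on $[0,T]$. The bound for $\NN_s(\theta(T))$ follows from Lemma~\ref{low} with $\ell=1$.
\end{proof}

\subsection{H\"older estimate}

\begin{proposition}\label{holder}
There is $c>0$ such that, for $1\le t<\sigma$,
\[
\|\theta(t)\|_{C^{\alpha(t)}}\lesssim r(t)^{7/8},\qquad \alpha(t):=c\,r(t)^{-7/8}.
\]
\end{proposition}

\begin{proof}
Let $r:=r(t)$ and $\tau:=c_1r^{-3/8}$ with $c_1\le1$. On $[t-\tau,t]$, the definition of $\sigma$ gives
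\[
\|\diver(G(\cdot)-G(t-\tau))\|_{H^4}\lesssim\tau^{1/3}r^{1/2}\le r^{3/8}.
\]
Moreover, $\|\theta(t-\tau)\|\lesssim r^{1/2}$ by Proposition~\ref{growth}. If $c_1$ is small, we can apply Lemma~\ref{smooth} on this interval with $Z=Cr^{3/8}$ and $A=Cr^{1/2}$. Since $A/\tau$ is a constant multiple of $r^{7/8}$, the result follows.
\end{proof}

\subsection{Weighted estimate for the velocity field}

We use the weight of \cite{NZ24b}:
\begin{equation}\label{weight}
\psi(t,x):=\varphi(x)\big(1-e^{-t/\varphi(x)}\big),\qquad \varphi(x):=(1+|x|^2)^{1/4}.
\end{equation}
It satisfies
\begin{equation}\label{psi}
(1-e^{-1})(t\wedge\varphi)\le\psi\le t\wedge\varphi,\qquad |\partial_t\psi|\le1,\qquad|\nabla\psi|\le1 .
\end{equation}
Without damping, the weighted $L^2$-norm need not stay bounded. We work instead in $L^p$ with $p$ large, where the growth is an arbitrarily small power of $t$.

\begin{proposition}\label{weighted}
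For any $p>2$ and $1\le t<\sigma$,
\[
\|\psi(t-1)u(t)\|_{L^p}\le C_p\,t^{2/p}r(t)^2 .
\]
\end{proposition}

\begin{proof}
Let $\tilde\psi(t):=\psi(t-1)$ and $\Theta:=\tilde\psi v$. Then $\Theta(1)=0$, and by \eqref{veq},
\[
\partial_t\Theta+u\cdot\nabla\Theta+\Lambda\Theta=F,
\]
where
\[
F:=\tilde\psi(z-\Lambda z-u\cdot\nabla z)+(\partial_t\tilde\psi+u\cdot\nabla\tilde\psi)v+[\Lambda,\tilde\psi]v .
\]
By Calder\'on's commutator theorem \cite{Cal65}, $\|[\Lambda,a]f\|\lesssim\|\nabla a\|_{L^\infty}\|f\|$ for any Lipschitz function $a$. Also, $\|\tilde\psi\Lambda z\|\lesssim\|\varphi\nabla z\|$ by Lemma~\ref{Ap}. Using \eqref{psi}, \eqref{zeta}, and Propositions~\ref{growth} and~\ref{holder}, we get
\[
\|F\|\lesssim\|\zeta\|_{\WW^5}(1+\|u\|)+\|v\|+\|u\|\|v\|_{L^\infty}\lesssim r(t)^2 .
\]

On finite time intervals, $\Theta$ and $u$ are bounded and belong to $L^2_tH^{1/2}$. We may therefore test the equation with $|\Theta|^{p-2}\Theta$, and the transport term vanishes. The positivity lemma \cite{CC04,Ju05} and the embedding $\dot H^{1/2}\subset L^4$ give
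\[
\langle\Lambda\Theta,|\Theta|^{p-2}\Theta\rangle\ge c_p\big\||\Theta|^{p/2}\big\|_{1/2}^2\ge c_p'\|\Theta\|_{L^{2p}}^p .
\]
On the other hand, by the H\"older and Young inequalities,
\begin{align*}
|\langle F,|\Theta|^{p-2}\Theta\rangle|&\le\|F\|\|\Theta\|_{L^{2p-2}}^{p-1}\le\|F\|\|\Theta\|_{L^p}\|\Theta\|_{L^{2p}}^{p-2}\\
&\le c_p'\|\Theta\|_{L^{2p}}^p+C_p\big(\|F\|\|\Theta\|_{L^p}\big)^{p/2}.
\end{align*}
Thus $\frac{\mathrm d}{\mathrm dt}\|\Theta\|_{L^p}^p\le C_p\|F\|^{p/2}\|\Theta\|_{L^p}^{p/2}$, and so $\|\Theta(t)\|_{L^p}\le C_pt^{2/p}r(t)^2$. By \eqref{zeta}, the same bound holds for $\tilde\psi\theta$. Lemma~\ref{Ap} transfers it to $\tilde\psi u$.
\end{proof}

Propositions~\ref{holder} and~\ref{weighted} together localize the large part of the velocity.

\begin{corollary}\label{localize}
For $\delta\in(0,1)$, let
\begin{equation}\label{wdef}
w(t,x):=\chi(x/t^\delta)\,(J_{t^\delta}u(t))(x).
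\end{equation}
There is a deterministic $T_0=T_0(\delta,R)\ge2$ such that $\|u(t)-w(t)\|_{L^\infty}\le\frac14$ for $T_0\le t<\sigma$.
\end{corollary}

\begin{proof}
Let $N:=t^\delta$ and $r:=r(t)$. By \eqref{Riesz} and Proposition~\ref{holder},
\[
\|u-J_Nu\|_{L^\infty}\le N^{-\alpha(t)}[u]_{\alpha(t)}\lesssim r^{7/4}\exp\big(-c\,\delta\,r^{-7/8}\log t\big).
\]
The right-hand side tends to zero as $t\to\infty$, because $r(t)\sim2\log t$.

Now let $|x|\ge t^\delta$ and $t\ge2$. By \eqref{psi}, $\psi(t-1)\gtrsim t^{\delta/2}$ on the ball $B(x,1)$. Proposition~\ref{weighted} with $p=16/\delta$ gives
\[
|J_Nu(x)|\lesssim N^{2/p}\|u\|_{L^p(B(x,1))}\le C_\delta\,t^{4/p-\delta/2}r^2=C_\delta\,t^{-\delta/4}r^2,
\]
which also tends to zero. Since $u-w=(u-J_Nu)+(1-\chi(\cdot/N))J_Nu$, the proof is complete.
\end{proof}

\section{Stability of solutions}\label{S4}

\subsection{The Foia\c s--Prodi type estimate}

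For a vector field $w$ and a function $\rho$, set $\fb(w,\rho):=\int\rho\,w\cdot\RR\rho\dd x$.

\begin{lemma}\label{form}
For $\rho\in H\cap L^2$, we have
\begin{equation}\label{bbound}
|\fb(w,\rho)|\le\|w\|_{L^\infty}\|\rho\|^2,\qquad |\fb(w,\rho)|\lesssim\|w\|_{H^3}\|\rho\|_{-1/2}^2 .
\end{equation}
If $\theta$ and $\tilde\theta$ are two solutions as in \eqref{stab}, $u=\RR^\perp\theta$, and $\rho:=\theta-\tilde\theta$, then
\begin{equation}\label{diff}
\frac12\frac{\mathrm d}{\mathrm dt}\|\rho\|_{-1/2}^2+\|\rho\|^2=\fb(u,\rho)+\langle g,\RR\rho\rangle .
\end{equation}
\end{lemma}

\begin{proof}
The first bound is clear. For the second, we symmetrize in Fourier variables:
\[
|\fb(w,\rho)|\lesssim\iint|\hat w(\xi+\xi')|\,\Big|\frac\xi{|\xi|}+\frac{\xi'}{|\xi'|}\Big|\,|\hat\rho(\xi)||\hat\rho(\xi')|\dd\xi\dd\xi'.
\]
The middle factor is at most $2|\xi+\xi'|\,|\xi|^{-1/2}|\xi'|^{-1/2}$. We conclude by the Young convolution inequality, since $\||\xi|\hat w\|_{L^1}\lesssim\|w\|_{H^3}$.

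The difference $\rho$ satisfies
\begin{equation}\label{rhoeq}
\partial_t\rho+\Lambda\rho=-\diver\Phi,\qquad \Phi:=u\rho+\tilde\theta\,\RR^\perp\rho+g .
\end{equation}
As $\Phi$ is square-integrable in $(t,x)$, we may pair this equation with $\Lambda^{-1}\rho$, first inserting a frequency cut-off and then removing it. The right-hand side becomes $\langle\Phi,\RR\rho\rangle$. The term containing $\tilde\theta$ drops out, because $\RR^\perp\rho\cdot\RR\rho=0$ pointwise.
\end{proof}

Fix $q\in(0,s-\frac12)$, and define $\epsilon$ and $\delta$ by
\[
q=s-\tfrac12-2\epsilon,\qquad \delta:=\frac{\epsilon}{7m},
\]
where $m$ is the integer in \eqref{nondeg}. In the rest of this section, constants may depend on $q$ and $R$. Let $\theta_0$ satisfy \eqref{Rdef}, let $w$ be given by \eqref{wdef}, and put $K:=t^{4\delta}$. Our feedback is the linear operator
\[
\LL(t)\rho:=-w\,S_K\rho-\RR(1-S_K)\big(w\cdot\RR S_K\rho\big).
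\]

\begin{proposition}\label{FP}
There is a deterministic $T_0\ge2$ such that, for $T_0\le t<\sigma$ and $\rho\in H\cap L^2$,
\begin{gather}
\fb(u(t),\rho)+\langle\LL(t)\rho,\RR\rho\rangle\le\tfrac12\|\rho\|^2,\label{FP1}\\
\|\LL(t)\rho\|_{\WW^m}\lesssim t^\epsilon\|\rho\| .\label{FP2}
\end{gather}
\end{proposition}

\begin{proof}
Write $\rho_l:=S_K\rho$ and $\rho_h:=\rho-\rho_l$. Since $\RR$ is an isometry,
\[
\langle\LL\rho,\RR\rho\rangle=-\int w\cdot(\rho_l\RR\rho+\rho_h\RR\rho_l)\dd x=\fb(w,\rho_h)-\fb(w,\rho).
\]
The left-hand side of \eqref{FP1} is therefore equal to $\fb(u-w,\rho)+\fb(w,\rho_h)$. The first term is at most $\frac14\|\rho\|^2$ by Corollary~\ref{localize}. For the second, Proposition~\ref{growth} gives $\|w\|_{H^3}\lesssim t^{3\delta}r(t)^{1/2}$, while $\|\rho_h\|_{-1/2}^2\le K^{-1}\|\rho\|^2$. By \eqref{bbound},
\[
|\fb(w,\rho_h)|\lesssim t^{-\delta}r(t)^{1/2}\|\rho\|^2,
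\]
so this term is also at most $\frac14\|\rho\|^2$ if $T_0$ is large enough.

The symbol of $\RR(1-S_K)$ is smooth, and all its derivatives are bounded uniformly in $K\ge1$. Hence this operator is uniformly bounded in $\WW^m$. Furthermore, $w$ is supported in $\{|x|\le2t^\delta\}$, and
\[
\|w\|_{C^m}\lesssim t^{(m+1)\delta}r(t)^{1/2},\qquad \|\rho_l\|_{H^m}\lesssim t^{4m\delta}\|\rho\|.
\]
Thus $\|\LL\rho\|_{\WW^m}\lesssim t^{(6m+1)\delta}r(t)^{1/2}\|\rho\|$, which implies \eqref{FP2}.
\end{proof}

\subsection{Decay estimate for an auxiliary process}\label{S42}

Let $\theta_0'\in\XX$ be a second initial condition satisfying \eqref{Rdef}, and let $\sigma'$ be the stopping time \eqref{sigma} for the solution $S(\theta_0',G)$. Set
\[
\Omega_0:=\{\sigma>T_0,\ \sigma'>T_0\}\in\mathscr F_{T_0}.
\]
We define the auxiliary process $\tilde\theta$ by
\begin{equation}\label{aux}
\tilde\theta=S\Big(\theta_0',G+\int_0^\cdot g\dd t'\Big),\qquad g(t)=\I_{\Omega_0}\I_{\{T_0\le t<\sigma\}}\LL(t)\big(\theta(t)-\tilde\theta(t)\big).
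\end{equation}

Let us check that this system has an adapted solution. Since $\LL(t)\rho$ depends only on the frequencies $|\xi|\le2K$ of $\rho$, the bound \eqref{FP2} shows that $\LL(t):H\to\WW^m$ is bounded, locally uniformly in $t$. Starting from $g^0=0$, we iterate \eqref{aux}. On a fixed interval $[0,T]$, comparison with $\theta$ in \eqref{stab} gives
\[
\|g^{n+1}(t)\|_{\WW^m}^2\le C_\omega\Big(1+\int_0^t\|g^n\|^2\dd t'\Big),
\]
with a random constant $C_\omega$ independent of $n$. So the iterates are uniformly bounded. By Proposition~\ref{WP}, the constant in \eqref{stab} is then uniform for all the corresponding solutions, whence
\[
\|g^{n+1}(t)-g^n(t)\|_{\WW^m}^2\le C_\omega'\int_0^t\|g^n-g^{n-1}\|^2\dd t'.
\]
The iterates are adapted and converge uniformly on $[0,T]$. Their limit solves \eqref{aux}.

\begin{proposition}\label{decay}
On the event $\Omega_0$, we have
\begin{equation}\label{dec1}
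\|\theta(t)-\tilde\theta(t)\|_{-1/2}\lesssim t^{-q},\qquad T_0\le t<\sigma .
\end{equation}
Moreover, almost surely,
\begin{equation}\label{dec2}
\int_\tau^\infty\|g(t)\|_{\WW^m}^2\dd t\lesssim(1+\tau)^{-2q},\qquad\tau\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
Since $g=0$ outside $\Omega_0$, we work on $\Omega_0$ and with $T_0\le t<\sigma$. Let $\rho:=\theta-\tilde\theta$ and $y:=\|\rho\|_{-1/2}^2$.

{\it Step 1.} Up to time $T_0$, the process $\tilde\theta$ coincides with $S(\theta_0',G)$. Hence $\NN_s(\rho(T_0))\lesssim1$ by Proposition~\ref{growth}. From \eqref{diff} and \eqref{FP1}, we get
\begin{equation}\label{mono}
y'+\|\rho\|^2\le0,\qquad\text{and so}\qquad \int_t^\sigma\|\rho\|^2\dd t'\le y(t)\lesssim1 .
\end{equation}

{\it Step 2.} By Proposition~\ref{growth} and \eqref{FP2}, the flux in \eqref{rhoeq} satisfies
\[
\|\Phi\|_{L^1}\le2\|\theta\|\|\rho\|+\|\rho\|^2+\|g\|_{L^1}\lesssim t^\epsilon\big(\|\rho\|+\|\rho\|^2\big).
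\]
The Duhamel formula and \eqref{kernel} give
\[
\|\Pi_1\rho(t)\|_{-s}\lesssim1+t^\epsilon\int_{T_0}^t(1+t-t')^{s-2}\big(\|\rho\|+\|\rho\|^2\big)\dd t'\lesssim t^\epsilon .
\]
In the last step we used \eqref{mono} and the fact that the kernel belongs to $L^2\cap L^\infty$.

{\it Step 3.} Splitting the Fourier space at $|\xi|=2/t\le1$, we obtain
\[
y\le(2/t)^{2s-1}\|\Pi_1\rho\|_{-s}^2+\tfrac t2\|\rho\|^2 .
\]
Together with \eqref{mono} and Step 2, this gives $y'+\frac2ty\lesssim t^{-2s+2\epsilon}$. We multiply by $t^2$ and integrate to find that
\[
y(t)\lesssim t^{1-2s+2\epsilon}=t^{-2q-2\epsilon},
\]
which proves \eqref{dec1}. By \eqref{FP2} and \eqref{mono},
\[
\int_t^{2t}\|g\|_{\WW^m}^2\dd t'\lesssim t^{2\epsilon}y(t)\lesssim t^{-2q}.
\]
Summation over dyadic intervals yields \eqref{dec2}.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S5}

\subsection{Recurrence}

Suppose that $\NN_{s_1}(\theta_0)\le\tau^{s_1-s}$. Since $s_1-s<\frac12$, we have $\|\theta_0\|_{-1/2}^2\le\tau$. In addition,
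\[
\NN_s(e^{-t\Lambda}\theta_0)\le\big(t^{-1/2}+t^{s-s_1}\big)\NN_{s_1}(\theta_0),
\]
and the mean value of the right-hand side over $[0,\tau]$ is at most $4$. By Corollary~\ref{cesaro}, there is $C_s$, independent of $s_1$ and $\tau$, such that
\[
\frac1\tau\int_0^\tau\big(\NN_s,P_t^*\lambda+P_t^*\lambda'\big)\dd t\le C_s .
\]
The integrand is at most $C_s$ for some $t\in[0,\tau]$. By the Chebyshev inequality, the recurrence property holds with $A:=2C_s$.

\subsection{Polynomial squeezing}

Let $\theta_0,\theta_0'$ be $\mathscr F_0$-measurable random variables with laws $\lambda,\lambda'$. The estimates of Sections~\ref{S3} and~\ref{S4} apply conditionally on $\mathscr F_0$. By Lemma~\ref{tail}, we can fix $R\ge A^2\vee2$ so large that
\[
\PP\{\sigma<\infty\}\le\tfrac14,\qquad \PP\{\sigma'<\infty\}\le\tfrac14 .
\]
Let $T_0$, $\Omega_0$, $\tilde\theta$, and $g$ be as in Section~\ref{S42}.

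\smallskip
{\it Step 1: change of measure.} Put $c_j:=b_j^{-1}\langle g,e_j\rangle$ and
\[
\ZZ_t:=\exp\Big(-\sum_j\int_0^tc_j\dd\beta_j-\frac12\sum_j\int_0^tc_j^2\dd t'\Big).
\]
By \eqref{nondeg} and \eqref{dec2}, we have $\sum_j\int_\tau^\infty c_j^2\dd t\le C(1+\tau)^{-2q}$ almost surely. Therefore $\ZZ$ is a uniformly integrable martingale, and
\begin{equation}\label{Zb}
\E\ZZ_\tau^{-1}\le C_2,\qquad \E|\ZZ_t/\ZZ_\tau-1|^2\le e^{C(1+\tau)^{-2q}}-1,\qquad t\ge\tau .
\end{equation}
By the Girsanov theorem, the processes $\beta_j+\int_0^\cdot c_j\dd t'$ are independent $\mathscr F_t$-Brownian motions under $\ZZ_\infty\PP$. Under this measure, $\tilde\theta$ is thus a solution of \eqref{SQG} with initial law $\lambda'$.

\smallskip
{\it Step 2: the measures $\nu$ and $\nu'$.} For $\tau\ge T_0$, let
\[
\Omega_\tau:=\Omega_0\cap\{\sigma>\tau\},\qquad \Upsilon:=\I_{\Omega_\tau}(1\wedge\ZZ_\tau),
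\]
and define
\[
(f,\nu):=\E\big[\Upsilon f(\theta(\tau))\big],\qquad (f,\nu'):=\E\big[\Upsilon f(\tilde\theta(\tau))\big].
\]
We have $\nu\le P_\tau^*\lambda$ because $\Upsilon\le1$, and $\nu'\le P_\tau^*\lambda'$ because $\Upsilon\le\ZZ_\tau$. Both measures have mass $\E\Upsilon$.

By the choice of $R$, $\PP(\Omega_\tau)\ge\frac12$. By \eqref{Zb}, $\PP\{\ZZ_\tau<(4C_2)^{-1}\}\le\frac14$. As $C_2\ge1$, it follows that $\E\Upsilon\ge(16C_2)^{-1}=:\delta_1$.

\smallskip
{\it Step 3: their evolution.} Let $t\ge\tau$ and $\|f\|_{\lip}\le1$. The variable $\Upsilon$ is $\mathscr F_\tau$-measurable. Using the Markov property of $\theta$ under $\PP$ and of $\tilde\theta$ under $\ZZ_\infty\PP$, we obtain
\[
(f,P_{t-\tau}^*\nu)-(f,P_{t-\tau}^*\nu')=\E\Big[\Upsilon\Big(f(\theta(t))-\frac{\ZZ_t}{\ZZ_\tau}f(\tilde\theta(t))\Big)\Big].
\]
The absolute value of this expression is at most
\[
\E|\ZZ_t/\ZZ_\tau-1|+2\,\PP\{\tau<\sigma<\infty\}+\E\big[\I_{\Omega_0\cap\{\sigma=\infty\}}\|\theta(t)-\tilde\theta(t)\|_{-1/2}\big].
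\]
Each term is $O(\tau^{-q})$, by \eqref{Zb}, Lemma~\ref{tail}, and \eqref{dec1}, respectively. This proves \eqref{squeeze} and completes the proof of Theorem~\ref{T2}.

\section{Proof of the Main Theorem}\label{S6}

\subsection{Convergence of the laws}

Fix $s\in(\frac12,1)$ and $q\in(0,s-\frac12)$. Choose $s'$ and $q'$ with $q<q'<s'-\frac12$ and $s'<s$, and let $a:=(s-s')/2$. We use Theorem~\ref{T2} with $s',s,q'$ in the roles of $s,s_1,q$.

\smallskip
{\it Step 1.} We claim that, for large $T$ and any probability measures $\lambda,\lambda'$ on $\XX$ concentrated on $\{\NN_s^2\le T^a\}$,
\begin{equation}\label{forget}
\|P_T^*\lambda-P_T^*\lambda'\|_\LL^*\lesssim T^{-q}.
\end{equation}
Let $n:=\lceil4\delta_1^{-1}\log T\rceil$, $\tau:=T/(2n)$, and $\Gamma:=\{\NN_s\le\tau^{2a}\}$. Lemma~\ref{tail} and Proposition~\ref{growth} with $R=T^a$ show that, for large $T$,
\begin{equation}\label{Gamma}
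P_t^*\lambda(\Gamma^c)\le T^{-1},\qquad P_t^*\lambda'(\Gamma^c)\le T^{-1},\qquad 0\le t\le T .
\end{equation}
We construct measures $\lambda_k\le P_{2k\tau}^*\lambda$ and $\lambda_k'\le P_{2k\tau}^*\lambda'$ with a common mass $p_k$, for $0\le k\le n$. We start from $\lambda_0=\lambda$, $\lambda_0'=\lambda'$ and set
\[
\lambda_{k+1}:=P_{2\tau}^*\lambda_k-\nu_k,\qquad \lambda_{k+1}':=P_{2\tau}^*\lambda_k'-\nu_k',
\]
where $\nu_k,\nu_k'$ are chosen as follows.

If $p_k\le2/T$, take $\nu_k=\nu_k'=0$. Otherwise, by \eqref{Gamma}, each of $\lambda_k,\lambda_k'$ dominates $p_k/2$ times a probability measure on $\Gamma$. By recurrence, there is $t_k\in[0,\tau]$ such that each of $P_{t_k}^*\lambda_k$, $P_{t_k}^*\lambda_k'$ dominates $p_k/4$ times a probability measure on $B$. We apply the squeezing property to these two probability measures with the time $2\tau-t_k\ge\tau\ge T_0$. This gives $\nu_k\le P_{2\tau}^*\lambda_k$ and $\nu_k'\le P_{2\tau}^*\lambda_k'$ of equal mass at least $\delta_1p_k/4$, such that
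\[
\sup_{t\ge0}\|P_t^*\nu_k-P_t^*\nu_k'\|_\LL^*\lesssim\tau^{-q'}.
\]

By construction, $p_n\le(2/T)\vee(1-\delta_1/4)^n\le2/T$. Moreover,
\[
P_T^*\lambda=\lambda_n+\sum_{k<n}P_{T-2(k+1)\tau}^*\nu_k,
\]
and similarly for $\lambda'$. The left-hand side of \eqref{forget} is thus at most $4/T+Cn\tau^{-q'}\lesssim T^{-q}$.

\smallskip
{\it Step 2.} Let $\theta_0\in\XX\cap\dot H^{-s}$, and let $T$ be large with $T^{a/3}\ge\NN_s(\theta_0)^2$. By Lemma~\ref{tail} and Proposition~\ref{growth} with $R=T^{a/3}$, for each $t\le T$ the measure $P_t(\theta_0,\cdot)$ gives mass at least $1-1/T$ to $\{\NN_s^2\le T^a\}$. Hence \eqref{forget} implies that
\[
\|P_{T+t}(\theta_0,\cdot)-P_T(\theta_0,\cdot)\|_\LL^*\lesssim T^{-q},\qquad0\le t\le T .
\]
The probability measures on $H$ form a complete metric space for $\|\cdot\|_\LL^*$. Summing over dyadic times, we see that $P_T(\theta_0,\cdot)$ converges to a probability measure $\mu$ on $H$, and that
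\[
\|P_T(\theta_0,\cdot)-\mu\|_\LL^*\lesssim T^{-q}\qquad\text{for }T\ge C+\NN_s(\theta_0)^{6/a}.
\]
By \eqref{forget}, $\mu$ is also the limit of $P_T(0,\cdot)$. It therefore depends neither on $\theta_0$ nor on $s$. For smaller $T$, we bound the distance by $2$. This proves \eqref{rate} with $k=6q/a$.

\subsection{Stationarity and uniqueness}

The averages $\mu_\tau:=\tau^{-1}\int_0^\tau P_t(0,\cdot)\dd t$ converge weakly to $\mu$, and so do the measures $P_1^*\mu_\tau$. By Corollary~\ref{cesaro}, $(\NN_s,\mu_\tau)\le C_s$. Since $\NN_s:H\to[0,\infty]$ is lower semicontinuous,
\begin{equation}\label{mumom}
(\NN_s,\mu)<\infty\qquad\text{for all }s\in(\tfrac12,1).
\end{equation}
By Lemma~\ref{tail} and Propositions~\ref{growth} and~\ref{holder}, for any $R\ge2$ there is a set
\[
\Gamma_R=\{\theta\in H:\|\theta\|+\|\theta\|_{C^{\alpha_R}}\le C_R\}\subset\XX
\]
such that $P_1(\theta_0,\Gamma_R)\ge1-CRe^{-R}$ whenever $\NN_s(\theta_0)^2\le R$. It follows that $P_1^*\mu_\tau(\Gamma_R)\ge1-CR^{-1/2}$. As $\Gamma_R$ is closed in $H$, the same bound holds for $\mu(\Gamma_R)$. Hence $\mu(\XX)=1$.

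Consequently, $P_\tau(0,\cdot)\to\mu$ weakly as measures on $\XX$. Since $P_t$ preserves $C_b(\XX)$, the measure $\mu$ is stationary.

Let $\mu'$ be any stationary measure on $\XX$. For $\ell,L\ge1$, consider the bounded continuous function $f(\theta):=L\wedge\|(1-\Pi_\ell)\theta\|_{-s}$. For every $\theta_0\in\XX$, we have $\|(1-\Pi_\ell)e^{-t\Lambda}\theta_0\|_{-s}\to0$ as $t\to\infty$. So Corollary~\ref{cesaro} gives
\[
\limsup_{\tau\to\infty}\frac1\tau\int_0^\tau P_tf(\theta_0)\dd t\le C_s .
\]
By stationarity and the Fatou lemma, $(f,\mu')\le C_s$. Letting $\ell,L\to\infty$, we find that $\mu'$ is concentrated on $\XX\cap\dot H^{-s}$. On this set $P_t(\theta_0,\cdot)\to\mu$, and therefore $\mu'=\mu$.

\subsection{Optimality of the rate}

Let $q>s-\frac12$, and choose $s<s_1<s_2<1$ with $s_1-\frac12<q$. Define $\theta_0$ by
\[
\hat\theta_0(\xi):=|\xi|^{s_1-1}\I_{\{|\xi|\le1\}} .
\]
Then $\theta_0\in\XX\cap\dot H^{-s}$. For $t\ge1$, we use the test function
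\[
f_t(\theta):=1\wedge\|\Pi_t\theta\|_{-1/2},\qquad \|f_t\|_{\lip}\le2 .
\]
A direct computation gives $\|\Pi_te^{-t\Lambda}\theta_0\|_{-1/2}\gtrsim t^{1/2-s_1}$. By Lemma~\ref{low} with the exponent $\frac12$ and $\ell=t$, and by \eqref{mean},
\[
\E\|\Pi_t(\theta(t)-e^{-t\Lambda}\theta_0)\|_{-1/2}\lesssim t^{-1/2}.
\]
Finally, $f_t(\theta)\le t^{1/2-s_2}\|\theta\|_{-s_2}$, so that $(f_t,\mu)\lesssim t^{1/2-s_2}$ by \eqref{mumom}. For large $t$, we conclude that
\[
\E f_t(\theta(t))-(f_t,\mu)\gtrsim t^{1/2-s_1}.
\]
This is incompatible with \eqref{rate}, and the Main Theorem is proved.

\appendix

\section{Well-posedness and smoothing}\label{SA}

This appendix is deterministic. Let $G\in C([0,T];\WW^5)$ with $G(0)=0$, and now put $z:=\diver G$. Fix $Z\ge1$ such that $\|z(t)\|_{H^4}\le Z$ on $[0,T]$. For $\varepsilon\in(0,1)$, we approximate $\theta-z$ by the solution of
\begin{equation}\label{visc}
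\begin{cases}
\partial_tv+u\cdot\nabla v+\Lambda v-\varepsilon\Delta v=F:=-u\cdot\nabla z-\Lambda z,\\
u=\RR^\perp(v+z),\qquad v(0)=J_{1/\varepsilon}\theta_0 .
\end{cases}
\end{equation}
The force satisfies
\begin{equation}\label{Fb}
\|F\|_{L^p}\lesssim Z(\|v\|_{L^p}+Z),\qquad p=2,4 .
\end{equation}
The problem \eqref{visc} is subcritical. By \eqref{Fb} and standard parabolic theory, it has a unique solution $v\in C([0,T];H^4)\cap C^1([0,T];H^2)$, which depends continuously on $(\theta_0,G)$.

Let $\mathcal U(t,t')$ be the evolution family of the linear operator on the left-hand side of \eqref{visc}. Since $\diver u=0$, it is a contraction in every $L^p$. Nash's argument, based on the inequality $\|f\|^3\lesssim\|f\|_{L^1}\|f\|_{1/2}^2$, duality, and interpolation, gives
\begin{equation}\label{nash}
\|\mathcal U(t,t')\|_{L^p\to L^{p_1}}\lesssim(t-t')^{-2(1/p-1/p_1)},\qquad1\le p\le p_1\le\infty ,
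\end{equation}
with a constant independent of $u$ and $\varepsilon$; cf.\ \cite{CC04}.

The next lemma uses the first-contact argument of \cite{KNV07} and the lower bound for $\Lambda$ of \cite{CV12}. As in \cite{Kis11}, the increments of the velocity are bounded by the dissipation. For deterministic forces, an exponent of the same size was obtained in \cite{CTV15,CCV16}.

\begin{lemma}\label{modulus}
There is an absolute constant $c_0\in(0,\frac12]$ with the following property. Suppose that $t_1-t_0\le1$ and that $\|v\|_{L^\infty}$, $\|v\|$, and $Z$ are bounded by $M$ on $[t_0,t_1]$. Let $0<\alpha\le c_0/M$, $\ell\in(0,1]$, and
\[
K(t):=8M(t-t_0+\ell)^{-\alpha}.
\]
If $[v(t_0)]_\alpha<K(t_0)$, then $[v(t)]_\alpha<K(t)$ on $[t_0,t_1]$.
\end{lemma}

\begin{proof}
{\it Step 1: the contact point.} Suppose the contrary. The function $v$ is Lipschitz in $x$ and vanishes at infinity, uniformly in time. So there is a first time $t>t_0$ at which $[v(t)]_\alpha=K:=K(t)$, and this seminorm is attained. Thus there are $x_0$ and $a\ne0$ such that, with $d:=|a|$, the function
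\[
V(x):=v(t,x+a)-v(t,x)
\]
has its maximum $Kd^\alpha$ at $x_0$. At this point,
\begin{equation}\label{contact}
\begin{gathered}
\partial_tV\ge K'(t)d^\alpha,\qquad \Delta V\le0,\\
\nabla v(x_0+a)=\nabla v(x_0),\qquad |\nabla v(x_0)|=\alpha Kd^{\alpha-1}.
\end{gathered}
\end{equation}
Since $Kd^\alpha\le2M$, we have
\begin{equation}\label{dsmall}
d\le4^{-1/\alpha}(t-t_0+\ell)\le2\cdot4^{-1/\alpha}\le1 .
\end{equation}
Let
\[
\DD:=\Lambda V(x_0)=\frac1{2\pi}\int\frac{V(x_0)-V(x_0+y)}{|y|^3}\dd y,
\]
and note that the integrand is non-negative.

{\it Step 2: dissipation and velocity.} Let $n\in\{2,3\}$ and $L\ge2d$. Let $k$ be a smooth kernel vanishing for $|y|\le L$, with $|k|\lesssim|y|^{-n}$ and $|\nabla k|\lesssim|y|^{-n-1}$. The function $k(y-a)-k(y)$ has zero integral, so
\begin{align}
\Big|\int k(y)V(x_0+y)\dd y\Big|&=\Big|\int\big(k(y-a)-k(y)\big)\big(v(x_0+y)-v(x_0)\big)\dd y\Big|\notag\\
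&\lesssim dKL^{\alpha+1-n}.\label{far}
\end{align}
Taking $k(y)=(1-\chi(y/L))|y|^{-3}$, we obtain $\DD\ge cKd^\alpha L^{-1}-CdKL^{\alpha-2}$. If $L$ is a large absolute multiple of $d$, this gives
\begin{equation}\label{Dlow}
\DD\gtrsim Kd^{\alpha-1}\ge K\ge M .
\end{equation}

The kernel of $\RR^\perp$ is odd and homogeneous of degree $-2$. We split it with the cut-off $\chi(y/2d)$. In the near part we may subtract $V(x_0)$, so this part of $\RR^\perp V(x_0)$ is at most $Cd\DD$. By \eqref{far}, the far part is at most $CKd^\alpha$. Adding the contribution of $z$ and using \eqref{Dlow}, we get
\begin{equation}\label{du}
|u(x_0+a)-u(x_0)|\lesssim d\DD+Kd^\alpha+Md\lesssim d\DD .
\end{equation}

{\it Step 3: the contradiction.} By \eqref{contact} and \eqref{du}, the transport terms at $x_0+a$ and $x_0$ differ by at most $C\alpha Kd^\alpha\DD\lesssim\alpha M\DD$.

By \eqref{Riesz} and \eqref{Dlow}, $\|u\|_{L^\infty}\lesssim K/\alpha\lesssim\DD/\alpha$. As $M\le1/\alpha$, it follows from \eqref{du} and \eqref{dsmall} that
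\[
|F(x_0+a)-F(x_0)|\lesssim Md\,\big(\DD+\|u\|_{L^\infty}+1\big)\lesssim\alpha^{-2}4^{-1/\alpha}\DD .
\]
Finally, \eqref{dsmall} and \eqref{Dlow} give $|K'(t)|d^\alpha\le\alpha Kd^{\alpha-1}\lesssim\alpha\DD$.

Substituting these bounds into the equation for $V$, we arrive at
\[
0\le\partial_tV(x_0)-K'(t)d^\alpha\le-\DD\big(1-C\alpha M-C\alpha^{-2}4^{-1/\alpha}\big).
\]
The right-hand side is negative if $c_0$ is small enough, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{WP}]
{\it Existence.} By \eqref{Fb} and the Gronwall inequality, the solutions of \eqref{visc} are bounded in $L^\infty_t(L^2\cap L^4)\cap L^2_tH^{1/2}$, uniformly in $\varepsilon$. By \eqref{nash},
\[
\|v(t)\|_{L^\infty}\le\|\theta_0\|_{L^\infty}+C\int_0^t(t-t')^{-1/2}\|F\|_{L^4}\dd t',
\]
so they are uniformly bounded. We apply Lemma~\ref{modulus} on successive unit intervals, with $\alpha$ not exceeding the H\"older exponent of $\theta_0$ and with $\ell$ small. This gives a uniform bound in $L^\infty_tC^\alpha$. All these bounds depend on $G$ only through $Z$.

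Since $\partial_tv$ is bounded in $L^\infty_tH^{-2}$, a subsequence converges locally uniformly in $(t,x)$, and weakly in $L^2$ for each $t$. If $v$ denotes the limit, then $\theta:=v+z$ solves \eqref{int}.

As $H^{1/2}\cap L^\infty$ is an algebra, $u\theta\in L^2_tH^{1/2}$. Hence $\partial_tv\in L^2_tH^{-1/2}$ and $v\in C_tL^2$. Also, $\partial_tv=\diver(\RR\theta-u\theta)\in L^\infty_t\dot H^{-1}$. By interpolation, $\theta\in C_tH$.

{\it Stability and uniqueness.} By \eqref{Riesz}, we can choose $N$ such that $\|u-J_Nu\|_{L^\infty}\le\frac14$ on $[0,T]$. Lemma~\ref{form}, which holds for any two solutions in the stated class, then gives
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|\rho\|_{-1/2}^2+\|\rho\|^2\le\frac12\|\rho\|^2+CN^3\|\theta\|\|\rho\|_{-1/2}^2+\|g\|^2 .
\]
This implies \eqref{stab} and uniqueness. In particular, the whole family of approximations converges, and the measurability assertion follows.
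\end{proof}

\begin{lemma}\label{smooth}
Let $\theta=S(\theta_0,G)$ on $[0,\tau]$. Assume that $\tau Z\le1$ and $A\ge Z\vee\|\theta_0\|$. Then, with absolute constants $c,C>0$,
\[
\|\theta(\tau)\|_{C^\alpha}\le CA/\tau,\qquad\alpha:=c\,\tau/A .
\]
\end{lemma}

\begin{proof}
It suffices to prove this bound for the solutions of \eqref{visc}, uniformly in $\varepsilon$. By \eqref{Fb} and the Gronwall inequality, $\|v\|\lesssim A$ and $\|F\|\lesssim ZA$ on $[0,\tau]$. We now use the Duhamel formula and \eqref{nash} twice:
\begin{gather*}
\|v(t)\|_{L^4}\lesssim t^{-1/2}A+t^{1/2}ZA\lesssim t^{-1/2}A,\\
\|v(t)\|_{L^\infty}\lesssim t^{-1}A+ZA\int_0^t(t-t')^{-1/2}(t')^{-1/2}\dd t'\lesssim t^{-1}A .
\end{gather*}
Thus Lemma~\ref{modulus} applies on $[\tau/2,\tau]$ with $M=CA/\tau$ and $\alpha=c_0/M$. Its hypothesis at the initial time holds for all small $\ell$, since $v(\tau/2)$ is Lipschitz and bounded. We obtain $[v(\tau)]_\alpha\le8M(\tau/2)^{-\alpha}$, and this is at most $CM$ because $\alpha\le\tau$.
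\end{proof}

\section{Weighted estimate for the Riesz transforms}

A weight $\mathfrak w$ belongs to the Muckenhoupt class $A_p$ if
\[
[\mathfrak w]_{A_p}:=\sup_{\text{balls }B}\Big(\frac1{|B|}\int_B\mathfrak w\Big)\Big(\frac1{|B|}\int_B\mathfrak w^{-1/(p-1)}\Big)^{p-1}<\infty .
\]
For $1<p<\infty$, the norm of $\RR$ in $L^p(\mathfrak w\dd x)$ is bounded by a quantity depending only on $p$ and on an upper bound for $[\mathfrak w]_{A_p}$; see \cite{CF74,Pet08}. The case $p=2$, $t\ge1$ of the following lemma is due to Nersesyan and Zhao \cite{NZ24b}.

\begin{lemma}\label{Ap}
For any $p\ge2$ and $t\ge0$, we have $\|\psi(t)\RR f\|_{L^p}\le C_p\|\psi(t)f\|_{L^p}$.
\end{lemma}

\begin{proof}
We may assume that $t>0$. By \eqref{psi}, it suffices to bound $[t^p\wedge\varphi^p]_{A_p}$ uniformly in $t$. The weight $\mathfrak w:=\varphi^p=(1+|x|^2)^{p/4}$ belongs to $A_p$, because $0<p/2<2(p-1)$. For any $c>0$, the mean of $c\wedge\mathfrak w$ over a ball exceeds neither $c$ nor the mean of $\mathfrak w$. Moreover,
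\[
(c\wedge\mathfrak w)^{-1/(p-1)}\le c^{-1/(p-1)}+\mathfrak w^{-1/(p-1)} .
\]
Hence $[c\wedge\mathfrak w]_{A_p}\le2^{p-1}(1+[\mathfrak w]_{A_p})$, and we take $c=t^p$.
\end{proof}

\end{document}
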